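\documentclass[11pt]{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\newcommand\CC{\mathbb{C}}
\newcommand\RR{\mathbb{R}}
\newcommand\ZZ{\mathbb{Z}}
\newcommand\bM{\mathbf{M}}
\newcommand\one{\mathbf{1}}
\newcommand\sE{\mathcal{E}}
\newcommand\sM{\mathcal{M}}
\newcommand\tr{\operatorname{tr}}
\newcommand\Ric{\operatorname{Ric}}
\newcommand\Div{\operatorname{div}}
\newcommand\vol{\operatorname{vol}}
\newcommand\SO{\operatorname{SO}}
\newcommand\PU{\operatorname{PU}}
\newcommand\U{\operatorname{U}}

\begin{document}

\title[Monopoles with Two Spinors and Compactness]
{Unitary Monopoles with Two Spinors, the Bianchi Identity, and Compactness
for Line Bundles of Positive Square}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
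We prove that the Seiberg-Witten equations with two spinors, coupled to the
Levi-Civita connection on the negative half-spin bundle, have a compact
moduli space whenever the line bundle has positive square. Although the
quadratic term in these equations is not proper, the theorem holds on every
closed, oriented four-manifold, for every metric and every perturbation. It
fails for each non-positive value of the square. We obtain it as the
rank-one case of an a priori bound for $\U(n)$ monopoles, which in rank two
is governed by the Bogomolov-Miyaoka-Yau expression $c_1^2-3c_2$. We also
show that every Seiberg-Witten basic class $c$ of a K\"ahler surface $Y$ with
its orientation reversed obeys the sharp inequality
$|c\cdot K_Y|\le 3\sigma(Y)$.
\end{abstract}
\maketitle

\section{Introduction}
\label{sec:Intro}

\subsection{Main results}
The $\SO(3)$-monopole cobordism which Feehan and Leness use in
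\cite{FLLevelOne} rests on an a priori bound for the spinor. That bound is
available because the quadratic term in the monopole equations is proper.
With two spinors the quadratic term vanishes along a cone, and sequences of
solutions can escape to infinity \cite{BW,HW,TaubesU1}. In this article we
show that, for one natural two-spinor system, a topological inequality
prevents this escape.

Throughout, $(X,g)$ is a closed, connected, oriented, smooth Riemannian
four-manifold. Let $L$ be a Hermitian line bundle over $X$ and let $\eta$ be
a real self-dual two-form. We consider the equations
\begin{equation}
\label{eq:Abelian}
(iF_A+2i\,\phi\wedge\bar\phi)^+=\eta,
\qquad
(d_A\phi)^-=0,
\qquad
d_A^*\phi=0,
\end{equation}
for a unitary connection $A$ on $L$ and a one-form $\phi\in\Omega^1(X;L)$. We
write $\sM_L(g,\eta)$ for the space of gauge-equivalence classes of
solutions. Locally $T^*X\otimes\CC=S^+\otimes S^-$, where $S^\pm$ are the
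half-spin bundles. The last two equations in \eqref{eq:Abelian} then say that
$\phi$ is in the kernel of the Dirac operator coupled to $S^-\otimes L$. So
\eqref{eq:Abelian} is the Seiberg-Witten system with two spinors whose
auxiliary connection is the Levi-Civita connection on $S^-$. We prove

\begin{thm}
\label{thm:Compact}
Let $L$ be a Hermitian line bundle over $X$ with $c_1(L)^2>0$. Then
$\sM_L(g,\eta)$ is compact for every metric $g$ and every perturbation
$\eta$. More generally, if $(g_\nu,\eta_\nu)\to(g,\eta)$ in $C^\infty$, then
any sequence of points $[A_\nu,\phi_\nu]\in\sM_L(g_\nu,\eta_\nu)$ has a
subsequence which converges in $C^\infty$ after gauge transformations.
\end{thm}

The theorem makes no genericity assumption, and no assumption about the
curvature or topology of $X$. In particular, $X$ may carry the
$\ZZ/2$-harmonic one-forms which are responsible for non-compactness in other
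line bundles. The hypothesis on $L$ is sharp; see Proposition
\ref{prop:Sharp}.

Compactness allows us to define invariants and to compute them. Write
$\ell=c_1(L)$ and $k=\ell^2-1+b_1(X)-b^-(X)$. The expected dimension of
$\sM_L(g,\eta)$ is $2k-1+b_1(X)-b^+(X)$. There are solutions with $\phi=0$ if
and only if the harmonic part of $\eta$ is $2\pi\ell^+$, where $\ell^+$ is the
self-dual part of the harmonic representative of $\ell$. When there are none,
let $U\in H^2(\sM_L(g,\eta);\ZZ)$ be the first Chern class of the base-point
fibration.

\begin{cor}
\label{cor:Invariants}
Assume that $\ell^2>0$ and that the harmonic part of $\eta$ is not
$2\pi\ell^+$. Then $\sM_L(g,\eta)$ has a virtual fundamental class in the
homology of the space of irreducible configurations modulo gauge, and the
following hold.
\begin{enumerate}
\item If $b^+(X)\ge2$, this class is zero.
\item Suppose $b^+(X)=1$ and write the harmonic part of $\eta$ as
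$2\pi s\ell^+$. If $s<1$, the class is zero. If $s>1$, $b_1(X)=0$, and
$k\ge1$, its pairing with $U^{k-1}$ is $\pm1$.
\end{enumerate}
\end{cor}

We deduce Theorem \ref{thm:Compact} from an estimate which is valid in every
rank. Let $E$ be a Hermitian vector bundle of rank $n$ over $X$, with
identity endomorphism $\one$. For $\phi\in\Omega^1(X;E)$, set
\begin{equation}
\label{eq:DefMu}
m(\phi)=i\,\phi\wedge\phi^*
\quad\text{and}\quad
\mu(\phi)=m(\phi)+(\tr m(\phi))\one .
\end{equation}
These two-forms take values in the Hermitian endomorphisms of $E$. The
rank-$n$ version of \eqref{eq:Abelian} is
\begin{equation}
\label{eq:Monopole}
(iF_A+\mu(\phi))^+=\eta\one,
\qquad
(d_A\phi)^-=0,
\qquad
d_A^*\phi=0.
\end{equation}
Define
\begin{equation}
\label{eq:Discriminant}
D(E)=\langle n\,c_1(E)^2-2(n+1)\,c_2(E),[X]\rangle .
\end{equation}
Thus $D(E)=c_1(E)^2$ when $n=1$, and $D(E)=2(c_1(E)^2-3c_2(E))$ when $n=2$.

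\begin{thm}
\label{thm:Main}
Let $E$ be a Hermitian vector bundle of rank $n$ over $X$. Suppose that
$(g_\nu,\eta_\nu)\to(g,\eta)$ in $C^\infty$ and that $(A_\nu,\phi_\nu)$ solves
\eqref{eq:Monopole} on $E$ with parameters $(g_\nu,\eta_\nu)$. If
\begin{equation}
\label{eq:Threshold}
8\pi^2D(E)>(n-1)\|\eta\|_{L^2}^2,
\end{equation}
then the sequence $\phi_\nu$ is bounded in $C^0$.
\end{thm}

\subsection{An application to K\"ahler surfaces}
If the opposite orientation of $X$ is K\"ahler, the ordinary Seiberg-Witten
equations are a special case of \eqref{eq:Abelian}. The energy identity used
in the proof of Theorem \ref{thm:Main} then restricts the basic classes.

\begin{thm}
\label{thm:Kahler}
Let $Y$ be a compact, connected K\"ahler surface with canonical class $K$ and
$b^-(Y)\ge2$. Let $c$ be a Seiberg-Witten basic class of $Y$ with its
orientation reversed. Then, in the intersection form of $Y$,
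\begin{equation}
\label{eq:Kahler}
(K\pm c)^2\ge0
\quad\text{and}\quad
|c\cdot K|\le3\sigma(Y).
\end{equation}
If $c\cdot K=3\sigma(Y)$, there is a representation $\pi_1(Y)\to\PU(1,1)$
whose real Euler class is $\pm\frac12(K-c)$.
\end{thm}

The inequality $\sigma(Y)\ge0$ contained in \eqref{eq:Kahler} is due to Leung
\cite{Leung} and Kotschick \cite{Kotschick}, whose arguments for surfaces of
general type use K\"ahler-Einstein metrics. Our proof works with an arbitrary
K\"ahler metric.

The bound on $|c\cdot K|$ is attained by every holomorphic submersion
$Y\to B$ whose base and fiber have genus at least two. Indeed, the reversed
orientation is then symplectic by Thurston's construction, so
$c=K_{Y/B}-K_B$ is a basic class by \cite{TaubesSymp}, and
$c\cdot K=K_{Y/B}^2=3\sigma(Y)$.

\subsection{Discussion of the hypotheses of Theorems \ref{thm:Compact} and
\ref{thm:Main}}
The Levi-Civita connection matters because it makes the Dirac operator a part
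of the de Rham complex. We use this fact twice: it yields a topological
energy identity, and it makes the Bianchi identity
$d_Ad_A\phi=F_A\wedge\phi$ available.

The energy identity alone shows that \eqref{eq:Monopole} has no solutions
when $4\pi^2D(E)>n\|\eta\|_{L^2}^2$. The theorems therefore concern
perturbations beyond this range. By Corollary \ref{cor:Invariants} (2),
solutions do occur there.

The condition $c_1(L)^2>0$ cannot be weakened:

\begin{prop}
\label{prop:Sharp}
For every integer $j\ge0$ there are a compact K\"ahler surface $(X,g)$ and a
line bundle $L$ with $c_1(L)^2=-j$ such that $\sM_L(g,0)$ is not compact.
\end{prop}

\subsection{Role of these results in the monopole approach to geography}
The program to which \cite{FLLevelOne} belongs led to a proof of Witten's
formula subject to a gluing hypothesis \cite{FLWitten}; see \cite{GNY} for
projective surfaces. Feehan and Leness have since turned to the
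Bogomolov-Miyaoka-Yau inequality $c_1^2\le3c_2$ for four-manifolds with
non-zero Seiberg-Witten invariants \cite{FLMorse,FLHermitian}. That inequality
is open even for simply-connected symplectic four-manifolds
\cite[\S 6]{FHP}.

This problem motivates the equations \eqref{eq:Monopole}. They are the
Kapustin-Witten equations \cite{KW} for the real group $\PU(n,1)$, perturbed
along the center of its maximal compact subgroup. On a K\"ahler surface they
contain Simpson's equations for a system of Hodge bundles \cite{Simpson}. In
that setting, rank one gives Bogomolov's theorem that a line subsheaf of the
cotangent bundle of positive degree has non-positive square, a main
ingredient of Miyaoka's proof \cite{Miyaoka}. Rank two gives Simpson's proof
of the inequality itself.

We do not prove the Bogomolov-Miyaoka-Yau inequality here. A proof by way of
\eqref{eq:Monopole} would have to follow rank-two solutions from very large
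perturbations down to $\eta=0$, and Theorem \ref{thm:Main} controls them only
in the range \eqref{eq:Threshold}. What we settle completely is the
corresponding compactness problem in rank one.

\subsection{Comparison with earlier compactness theorems}
The equations with several spinors were studied on K\"ahler surfaces by Bryan
and Wentworth \cite{BW}. Haydys and Walpuski \cite{HW} in dimension three and
Taubes \cite{TaubesU1} in dimension four described the rescaled limits of
unbounded sequences of solutions. Related results appear in
\cite{TaubesSL2,WZ,Parker}. These theorems identify the limit but do not
exclude it, and Doan and Walpuski \cite{DW} showed that in dimension three
such limits cannot always be avoided in one-parameter families. Doan
\cite{Doan} obtained compactness for generic circle-invariant parameters on
the product of a surface and a circle. Haydys \cite{Haydys} studied the
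relation between the two-spinor equations and flat
$\operatorname{PSL}(2,\RR)$ connections on three-manifolds. We know of no
earlier compactness theorem for a two-spinor system which holds on all closed
four-manifolds, for all metrics and all perturbations.

One step of our proof, Proposition \ref{prop:UC}, is a unique continuation
theorem of a kind familiar from \cite{HW,TaubesSL2,TaubesU1}. As in those
papers, we use Almgren's frequency function, here with the polynomial weights
of \cite{Kukavica}. We include a proof because we need arbitrary rank and
varying parameters. The new step is Proposition \ref{prop:Decomposable}.

\subsection{Outline of the proof of Theorem \ref{thm:Compact}}
Write $G=iF_A+\mu(\phi)$, so that $G^+=\eta$. The energy identity says that
\begin{equation}
\label{eq:OutlineEnergy}
4\pi^2c_1(L)^2\le\int_X G\wedge G,
\end{equation}
and it bounds $G$ and $d_A\phi$ in $L^2$, however large $\phi$ may be. The
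Bianchi identity reads $G\wedge\phi=i\,d_A(d_A\phi)$, and its right-hand side
is therefore bounded in a weak sense.

Suppose now that $\|\phi\|_{L^2}\to\infty$. By unique continuation, the
rescaled forms have a non-zero limit almost everywhere. The weak limit of $G$
is annihilated by wedge product with this limit, so it is decomposable. Its
anti-self-dual part consequently has the same length as $\eta$. By lower
semicontinuity of the $L^2$ norm, the right-hand side of
\eqref{eq:OutlineEnergy} is non-positive in the limit, and so
$c_1(L)^2\le0$.

In rank $n$, a large $\phi$ takes values close to a line in $E$, and the
Bianchi identity controls only the curvature of that line. The curvature of
the complement accounts for the factor $n-1$ in \eqref{eq:Threshold}.

\subsection{Guide to the article}
In \S\ref{sec:Prelim} we derive the energy identity and two variational
identities. In \S\ref{sec:UC} we pass to the limit along an unbounded sequence
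of solutions and prove unique continuation. The Bianchi identity is applied
in \S\ref{sec:Bianchi}. The results stated above are proved in
\S\ref{sec:Proofs}.

\section{Preliminaries}
\label{sec:Prelim}

We record the algebraic properties of $\mu$ in \S\ref{subsec:Algebra} and
prove the energy identity in \S\ref{subsec:Energy}. In
\S\ref{subsec:Variation} we obtain two further identities from the fact that
solutions minimize a functional. Solutions are always smooth, $\|\cdot\|$ is
the $L^2$ norm, and $\Delta=d^*d$. We abbreviate
\[
F=iF_A,\qquad m=m(\phi),\qquad \mu=\mu(\phi),\qquad G=F+\mu,
\]
and write $\nabla$ for the covariant derivative defined by $A$ and $g$.

\subsection{The quadratic map}
\label{subsec:Algebra}
On Hermitian endomorphisms of $E$ we use the inner product
\begin{equation}
\label{eq:InnerProduct}
(H,H')=\tr(HH')-\frac{1}{n+1}\tr H\,\tr H'.
\end{equation}
It is positive definite because $(\tr H)^2\le n\tr H^2$, and
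$(\one,\one)=n/(n+1)$. All norms of Hermitian-valued forms refer to
\eqref{eq:InnerProduct}. A direct calculation gives
\begin{equation}
\label{eq:Dual}
(H,H'+(\tr H')\one)=\tr(HH').
\end{equation}
In a local orthonormal coframe, write $\phi=\sum_j\phi_j e^j$. Then
$m_{jk}=i(\phi_j\phi_k^*-\phi_k\phi_j^*)$.

\begin{lem}
\label{lem:Algebra}
The following hold at each point of $X$.
\begin{enumerate}
\item $\mu\wedge\phi=0$.
\item $(\mu\wedge\mu)=0$, that is, $|\mu^+|=|\mu^-|$.
\item If $\mu=0$, then $\phi=v\otimes z$ for a real covector $v$ and a vector
$z\in E$.
\end{enumerate}
\end{lem}

\begin{proof}
We have $m\wedge\phi=i\phi\wedge(\phi^*\wedge\phi)$ and
$\tr m=-i\phi^*\wedge\phi$, which gives (1). By \eqref{eq:Dual} and (1),
\[
(\mu\wedge\mu)=\tr(\mu\wedge m)=i\tr(\mu\wedge\phi\wedge\phi^*)=0.
\]
If $\mu=0$ then $m=0$, so $\phi_j\phi_k^*=\phi_k\phi_j^*$ for all $j,k$. If
$\phi_j\ne0$, this forces each $\phi_k$ to be a real multiple of $\phi_j$.
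\end{proof}

\subsection{The energy identity}
\label{subsec:Energy}
For any pair $(A,\phi)$ we have
\[
d(\phi^*\wedge d_A\phi)=(d_A\phi)^*\wedge d_A\phi-\phi^*\wedge F_A\wedge\phi,
\]
and $\phi^*\wedge F_A\wedge\phi=\tr(F\wedge m)=(F\wedge\mu)$. Stokes' theorem
therefore gives
\begin{equation}
\label{eq:Stokes}
\|(d_A\phi)^+\|^2-\|(d_A\phi)^-\|^2=\int_X(F\wedge\mu).
\end{equation}
By Chern-Weil theory,
\begin{equation}
\label{eq:ChernWeil}
\int_X(F\wedge F)=\frac{4\pi^2}{n+1}D(E).
\end{equation}
The next lemma is the perturbed form of a standard identity for the
Kapustin-Witten equations \cite[\S 3.3]{KW}.

\begin{lem}
\label{lem:Energy}
Every solution of \eqref{eq:Monopole} satisfies
\begin{equation}
\label{eq:Energy}
\frac{4\pi^2}{n+1}D(E)+2\|d_A\phi\|^2+\|G^-\|^2=\frac{n}{n+1}\|\eta\|^2.
\end{equation}
\end{lem}

\begin{proof}
By Lemma \ref{lem:Algebra} (2), \eqref{eq:Stokes}, and \eqref{eq:ChernWeil},
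\[
\|G^+\|^2-\|G^-\|^2=\int_X(G\wedge G)=\frac{4\pi^2}{n+1}D(E)+2\|d_A\phi\|^2.
\]
Now substitute $G^+=\eta\one$.
\end{proof}

\subsection{Variational identities}
\label{subsec:Variation}
The Bochner formula for $E$-valued one-forms is
\[
\|d_A\phi\|^2+\|d_A^*\phi\|^2
=\int_X|\nabla\phi|^2+\Ric(\phi,\phi)-(F,\mu).
\]
Subtracting \eqref{eq:Stokes}, we obtain
\begin{equation}
\label{eq:Weitzenbock}
2\|(d_A\phi)^-\|^2+\|d_A^*\phi\|^2
=\int_X|\nabla\phi|^2+\Ric(\phi,\phi)-2(F^+,\mu^+).
\end{equation}
Add $\|G^+-\eta\one\|^2$ to both sides. By Lemma \ref{lem:Algebra} (2) and
\eqref{eq:ChernWeil}, the resulting sum of squares differs from
\begin{equation}
\label{eq:Functional}
\sE(A,\phi)=\int_X|\nabla\phi|^2+\tfrac12|F|^2+\tfrac12|\mu|^2
+\Ric(\phi,\phi)-2(\eta\one,F+\mu)
\end{equation}
by a constant independent of $(A,\phi)$. Solutions of \eqref{eq:Monopole} are
therefore minima of $\sE$. Define a positive semidefinite symmetric
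two-tensor by
\begin{equation}
\label{eq:DefM}
M(v,v')=\operatorname{Re}\langle\nabla_v\phi,\nabla_{v'}\phi\rangle
+\tfrac12(\iota_vF,\iota_{v'}F).
\end{equation}
Its trace is $|\nabla\phi|^2+|F|^2$.

\begin{lem}
\label{lem:Variation}
Let $(A,\phi)$ solve \eqref{eq:Monopole}. Then
\begin{equation}
\label{eq:Bochner}
\tfrac12\Delta|\phi|^2+|\nabla\phi|^2+|\mu|^2+\Ric(\phi,\phi)
=2(\eta\one,\mu).
\end{equation}
Moreover, for every $C^1$ vector field $W$,
\begin{equation}
\label{eq:Stress}
\begin{aligned}
&\left|\int_X2\langle M,\nabla W\rangle
-\left(|\nabla\phi|^2+\tfrac12|F|^2+\tfrac12|\mu|^2\right)\Div W\right|
\\
&\qquad\le C\int_X|W||\phi||\nabla\phi|+C\|W\|_{C^1}(\|F\|+\|\mu\|).
\end{aligned}
\end{equation}
The constant $C$ depends only on bounds for the curvature and volume of $g$
and for $\|\eta\|_{C^1}$.
\end{lem}

\begin{proof}
Let $f$ be a real function. The first variation of $\sE$ in the direction
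$(\delta A,\delta\phi)=(0,f\phi)$ is
\[
\int_X\langle df,d|\phi|^2\rangle
+2f\left(|\nabla\phi|^2+|\mu|^2+\Ric(\phi,\phi)-2(\eta\one,\mu)\right).
\]
This vanishes for all $f$, which proves \eqref{eq:Bochner}.

To prove \eqref{eq:Stress} we may assume that $W$ is smooth. Take
$\delta A=\iota_WF_A$ and $\delta\phi=\nabla_W\phi$. Then
$\delta\mu=\nabla_W\mu$ and, since $d_AF=0$,
\[
(\delta F)_{jk}=(d_A\iota_WF)_{jk}
=(\nabla_WF)_{jk}+\sum_l(F_{lk}\nabla_jW_l+F_{jl}\nabla_kW_l).
\]
In the variation of $\nabla\phi$, the term containing $\delta A$ cancels the
curvature of $A$ which arises from commuting derivatives. Thus
\[
\delta(\nabla_j\phi)=\nabla^2_{W,e_j}\phi+\sum_l(\nabla_jW_l)\nabla_l\phi
+R(e_j,W)\phi,
\]
where $R$ is the Riemann curvature. Put
$q=|\nabla\phi|^2+\frac12|F|^2+\frac12|\mu|^2$. The preceding formulae give
\[
\delta q=Wq+2\langle M,\nabla W\rangle+O(|W||\phi||\nabla\phi|).
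\]
The variation of $\Ric(\phi,\phi)$ is also $O(|W||\phi||\nabla\phi|)$. The
last term of \eqref{eq:Functional} varies by
$-2\int_X(\eta\one,d_A\iota_WF+\nabla_W\mu)$. After integration by parts this
is bounded by the last term of \eqref{eq:Stress}. Since $\delta\sE=0$ and
$\int_XWq=-\int_Xq\Div W$, the estimate follows.
\end{proof}

\begin{lem}
\label{lem:Sup}
Let $(g_\nu,\eta_\nu)\to(g,\eta)$ in $C^\infty$. There are positive constants
$C$ and $r_0$, independent of $\nu$, such that every solution of
\eqref{eq:Monopole} with parameters $(g_\nu,\eta_\nu)$ satisfies
\begin{equation}
\label{eq:LocalMax}
\sup_{B_r(x)}|\phi|^2\le Cr^{-4}\int_{B_{2r}(x)}(1+|\phi|^2)
\qquad(x\in X,\ 0<r\le r_0),
\end{equation}
where the balls are defined by $g$, and
\begin{equation}
\label{eq:GlobalBounds}
\sup_X|\phi|^2+\|\nabla\phi\|^2+\|\mu\|^2\le C(1+\|\phi\|^2).
\end{equation}
\end{lem}

\begin{proof}
Identity \eqref{eq:Bochner} implies that
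\[
\tfrac12\Delta|\phi|^2+|\nabla\phi|^2+\tfrac12|\mu|^2\le C(1+|\phi|^2).
\]
Integration over $X$ bounds $\|\nabla\phi\|$ and $\|\mu\|$. The same
inequality shows that $1+|\phi|^2$ is a subsolution of a linear elliptic
equation with uniformly bounded coefficients. The local maximum principle
\cite[Theorem 9.20]{GT} gives \eqref{eq:LocalMax}, and hence the bound on
$\sup_X|\phi|^2$.
\end{proof}

\section{Unbounded sequences and unique continuation}
\label{sec:UC}

In this section and the next, $(A_\nu,\phi_\nu)$ is a sequence of solutions of
\eqref{eq:Monopole} on a fixed bundle $E$, with parameters
$(g_\nu,\eta_\nu)\to(g,\eta)$ in $C^\infty$, such that
\[
t_\nu=\|\phi_\nu\|\to\infty.
\]
We pass to subsequences without changing notation. We take limits of
gauge-invariant tensors only, so we shall not need the connections to
converge. The limits are constructed in \S\ref{subsec:Limit}, and unique
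continuation is proved in \S\ref{subsec:Frequency}.

\subsection{The limiting tensors}
\label{subsec:Limit}
Lemmas \ref{lem:Energy} and \ref{lem:Sup} give
\begin{equation}
\label{eq:Bounds}
\begin{gathered}
\|G_\nu\|+\|d_{A_\nu}\phi_\nu\|\le C,
\\
\sup_X|\phi_\nu|+\|\nabla\phi_\nu\|+\|\mu_\nu\|+\|F_\nu\|\le Ct_\nu .
\end{gathered}
\end{equation}
Since $|F|^2-|\mu|^2=(G,F-\mu)$, it follows that
\begin{equation}
\label{eq:Equipartition}
\int_X\left||F_\nu|^2-|\mu_\nu|^2\right|\le Ct_\nu.
\end{equation}
Define positive semidefinite symmetric tensors by
\[
T_\nu(v,v')=t_\nu^{-2}\operatorname{Re}\langle\phi_\nu(v),\phi_\nu(v')\rangle.
\]
By \eqref{eq:Bounds} they are bounded in $L^\infty$ and in $L^2_1$. We may
therefore assume that $T_\nu\to T$ weakly in $L^2_1$ and strongly in $L^2$,
with $T\in L^\infty$. The function
\[
u=\tr T
\]
is non-negative and has integral one.

The tensors $t_\nu^{-2}M_\nu$ defined by \eqref{eq:DefM} are bounded in $L^1$.
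We may assume that they converge weakly to a Radon measure $\bM$ with values
in the positive semidefinite symmetric two-tensors. Let $\lambda=\tr\bM$.

\begin{lem}
\label{lem:Limit}
Let $f$ be a non-negative $C^1$ function and let $W$ be a $C^1$ vector field.
Then
\begin{gather}
\label{eq:LimitBochner}
\int f\,d\lambda=-\frac12\int\langle df,du\rangle-\int f\langle\Ric,T\rangle,
\\
\label{eq:LimitStress}
\left|2\int\langle\nabla W,d\bM\rangle-\int\Div W\,d\lambda\right|
\le C\left(\int|W|u\right)^{1/2}\left(\int|W|\,d\lambda\right)^{1/2},
\\
\label{eq:LimitCS}
\left(\int f\,Wu\right)^2\le4\int fu\cdot\int f\,d\bM(W,W).
\end{gather}
Moreover, for $x\in X$ and $0<r\le r_0$,
\begin{equation}
\label{eq:LimitMax}
\operatorname*{ess\,sup}_{B_r(x)}u\le Cr^{-4}\int_{B_{2r}(x)}u.
\end{equation}
\end{lem}

\begin{proof}
Multiply \eqref{eq:Bochner} by $t_\nu^{-2}f$ and integrate. The term
containing $\eta$ is $O(t_\nu^{-1})$ by \eqref{eq:Bounds}. By
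\eqref{eq:Equipartition}, replacing $|\mu|^2$ by $|F|^2$ introduces an error
of the same order. The limit of the resulting identity is
\eqref{eq:LimitBochner}.

Next, divide \eqref{eq:Stress} by $t_\nu^2$ and use \eqref{eq:Equipartition}
in the same way. The last term tends to zero. To the other term on the right
we apply the Cauchy-Schwarz inequality and $|\nabla\phi|^2\le\tr M$. This
gives \eqref{eq:LimitStress}.

Inequality \eqref{eq:LimitCS} follows from the pointwise bound
$\bigl|W|\phi|^2\bigr|\le2|\phi|\,M(W,W)^{1/2}$ and the Cauchy-Schwarz
inequality. Finally, \eqref{eq:LimitMax} is the limit of
\eqref{eq:LocalMax}.
\end{proof}

\subsection{The frequency function}
\label{subsec:Frequency}
We may assume that $r_0$ is less than one and less than the injectivity
radius of $g$. Fix $x\in X$, let $\rho$ be the distance from $x$, and put
$V=\rho\nabla\rho$ on $B_{r_0}(x)$. Then $|V|=\rho$,
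$\nabla V=g+O(\rho^2)$, and $\Div V=4+O(\rho^2)$. For $0<r\le r_0$, set
$w=\max(r^2-\rho^2,0)$ and define
\begin{align*}
H(r)&=\int w^2u, & I(r)&=\int w^3\,d\lambda,
\\
J(r)&=\int w^2\,Vu, & P(r)&=\int w^2\,d\bM(V,V).
\end{align*}
The functions $H$ and $I$ are $C^1$, and $H$ is non-decreasing.

\begin{lem}
\label{lem:Doubling}
If $H(r_0)>0$, there is a constant $p$, depending on $x$, such that
\begin{equation}
\label{eq:Doubling}
H(r)\ge(r/r')^pH(r')\qquad(0<r\le r'\le r_0).
\end{equation}
\end{lem}

\begin{proof}
Equation \eqref{eq:LimitBochner} with $f=w^3$ gives
\begin{equation}
\label{eq:IJ}
I=3J+O(r^2H).
\end{equation}
Since $r^2=w+\rho^2$ on the support of $w$, we have
\[
rH'=4H+4\int\rho^2wu
\quad\text{and}\quad
rI'=6I+6\int\rho^2w^2\,d\lambda.
\]
Because $V(w^2)=-4\rho^2w$, integration by parts gives
$4\int\rho^2wu=J+4H+O(r^2H)$. Together with \eqref{eq:IJ}, this yields
\begin{equation}
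\label{eq:HPrime}
rH'=8H+\tfrac13I+O(r^2H).
\end{equation}
Now apply \eqref{eq:LimitStress} to $W=w^3V$, for which
\[
\nabla W=w^3\nabla V-6w^2V\otimes V
\quad\text{and}\quad
\Div W=w^3\Div V-6\rho^2w^2.
\]
The right-hand side of \eqref{eq:LimitStress} is at most $Cr^2(HI)^{1/2}$.
Hence
\[
6\int\rho^2w^2\,d\lambda=2I+12P+O(r^2(H+I)),
\]
and so
\begin{equation}
\label{eq:IPrime}
rI'=8I+12P+O(r^2(H+I)).
\end{equation}
Inequality \eqref{eq:LimitCS} says that $J^2\le4HP$. By \eqref{eq:IJ},
\begin{equation}
\label{eq:HP}
12HP\ge\tfrac13I^2-Cr^2HI.
\end{equation}

The set on which $H>0$ is an interval $(r_1,r_0]$. On this interval, put
$N=I/H$. From \eqref{eq:HPrime}, \eqref{eq:IPrime}, and \eqref{eq:HP},
\[
rN'\ge8N+\tfrac13N^2-N\left(8+\tfrac13N\right)-Cr^2(1+N)=-Cr^2(1+N).
\]
Thus $e^{Cr^2}(1+N)$ is non-decreasing, and $N$ is bounded on $(r_1,r_0]$. By
\eqref{eq:HPrime} there is a constant $p$ with $rH'\le pH$ on this interval.
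Integration gives \eqref{eq:Doubling} for $r>r_1$. Since $H$ is continuous,
this forces $r_1=0$.
\end{proof}

\begin{prop}
\label{prop:UC}
The function $u$ is positive almost everywhere on $X$.
\end{prop}

\begin{proof}
Let $Z$ be the set of points $x$ for which $H(r_0)=0$. This set is closed,
because $H(r_0)$ depends continuously on $x$. By Lemma \ref{lem:Doubling}, a
point lies in $Z$ if and only if $u$ vanishes almost everywhere on some
neighborhood of that point. So $Z$ is also open. As $X$ is connected and
$\int u=1$, the set $Z$ is empty.

Fix $x\in X$ and let $4r\le r_0$. Then $\int_{B_r(x)}u>0$, and
\eqref{eq:Doubling} gives
\[
\int_{B_{2r}(x)}u\le r^{-4}H(4r)\le4^pr^{-4}H(r)\le4^p\int_{B_r(x)}u.
\]
Combining this with \eqref{eq:LimitMax}, we find that
\[
\int_{B_r(x)}u\le
4^pC\,r^{-4}\vol\left(B_r(x)\cap\{u>0\}\right)\int_{B_r(x)}u.
\]
The set $\{u>0\}$ therefore has positive lower density at every point of $X$.
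By the Lebesgue density theorem, its complement has measure zero.
\end{proof}

\section{The Bianchi identity and the limiting curvature}
\label{sec:Bianchi}

We keep the notation of \S\ref{sec:UC}. In \S\ref{subsec:Line} we extract from
$G_\nu$ a real two-form which measures curvature in the direction of
$\phi_\nu$. In \S\ref{subsec:Decomposable} we show that its weak limit is
decomposable. When $n=1$, this two-form is $G_\nu$ itself.

\subsection{Curvature in the direction of the spinor}
\label{subsec:Line}
Define Hermitian endomorphisms of $E$ by
\[
S_{jk}=\tfrac12(\phi_j\phi_k^*+\phi_k\phi_j^*)
\quad\text{and}\quad
\Pi=|\phi|^{-2}\sum_j\phi_j\phi_j^*,
\]
with $\Pi=\one/n$ at points where $\phi=0$. Then $\Pi$ is positive
semidefinite and has trace one. Put
\[
\gamma_\nu=\tr(G_\nu\Pi_\nu).
\]
By \eqref{eq:Dual} we have $\tr(H\Pi)=(H,\Pi+\one)$ and
$|\Pi+\one|^2=\tr\Pi^2+1\le2$. Hence, with respect to $g_\nu$,
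\begin{equation}
\label{eq:GammaBounds}
\gamma_\nu^+=\eta_\nu
\quad\text{and}\quad
|\gamma_\nu^-|^2\le2|G_\nu^-|^2.
\end{equation}
We may assume that $\gamma_\nu$ converges weakly in $L^2$ to a real two-form
$\gamma$. Then $\gamma^+=\eta$ and $\gamma_\nu^-\to\gamma^-$ weakly.

\begin{lem}
\label{lem:RankOne}
The tensors $t_\nu^{-2}(S_\nu)_{jk}-(T_\nu)_{jk}\Pi_\nu$ tend to zero in
$L^2$.
\end{lem}

\begin{proof}
The expression $S_{jk}-\operatorname{Re}\langle\phi_j,\phi_k\rangle\Pi$ is a
continuous function of $\phi\in\RR^4\otimes\CC^n$, homogeneous of degree two.
By Lemma \ref{lem:Algebra} (3) it vanishes wherever $\mu(\phi)=0$. Since the
unit sphere is compact, for each $\varepsilon>0$ its norm is at most
$\varepsilon|\phi|^2+C_\varepsilon|\mu(\phi)|$. By \eqref{eq:Bounds}, the
$L^2$ norm in the statement is then at most
$C(\varepsilon+C_\varepsilon t_\nu^{-1})$.
\end{proof}

\subsection{Decomposability of the limit}
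\label{subsec:Decomposable}

\begin{prop}
\label{prop:Decomposable}
We have $\gamma\wedge\gamma=0$ almost everywhere on $X$. Consequently,
\begin{equation}
\label{eq:LowerBound}
\liminf_{\nu\to\infty}\|G_\nu^-\|^2\ge\tfrac12\|\eta\|^2.
\end{equation}
\end{prop}

\begin{proof}
The Bianchi identity and Lemma \ref{lem:Algebra} (1) give
\[
G\wedge\phi=F\wedge\phi=i\,d_A(d_A\phi).
\]
Let $\psi$ be a smooth real two-form. Pair this identity with $\psi\wedge\phi$
and integrate by parts. By \eqref{eq:Bounds},
\begin{equation}
\label{eq:Tested}
\left|\int_X\operatorname{Re}
\langle G_\nu\wedge\phi_\nu,\psi\wedge\phi_\nu\rangle\right|
\le\|d_{A_\nu}\phi_\nu\|\,\|d_{A_\nu}^*(\psi\wedge\phi_\nu)\|
\le C\|\psi\|_{C^1}t_\nu.
\end{equation}
In a local orthonormal coframe, the integrand on the left is
\[
\sum_{j,k}\langle\tr(G_\nu(S_\nu)_{jk})\wedge e^j,\psi\wedge e^k\rangle.
\]
Divide \eqref{eq:Tested} by $t_\nu^2$. Since $G_\nu$ is bounded in $L^2$,
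Lemma \ref{lem:RankOne} shows that
\[
\int_X\sum_{j,k}(T_\nu)_{jk}
\langle\gamma_\nu\wedge e^j,\psi\wedge e^k\rangle\to0.
\]
Here $T_\nu\to T$ strongly in $L^2$, $\gamma_\nu\to\gamma$ weakly in $L^2$,
and $g_\nu\to g$ uniformly. Therefore
\begin{equation}
\label{eq:WeakLimit}
\int_X\sum_{j,k}T_{jk}\langle\gamma\wedge e^j,\psi\wedge e^k\rangle=0.
\end{equation}
Because $T$ is bounded, \eqref{eq:WeakLimit} extends to all $\psi\in L^2$.

Take $\psi=\gamma$. In a coframe which diagonalizes $T$ at a given point, the
integrand is $\sum_jT_{jj}|\gamma\wedge e^j|^2$. This is non-negative, so it
vanishes almost everywhere. By Proposition \ref{prop:UC}, at almost every
point some $T_{jj}$ is positive, and then $\gamma\wedge e^j=0$. At such a
point $\gamma=e^j\wedge\theta$ for some covector $\theta$, and so
$\gamma\wedge\gamma=0$.

It follows that $\|\gamma^-\|=\|\gamma^+\|=\|\eta\|$. Inequality
\eqref{eq:LowerBound} is now a consequence of \eqref{eq:GammaBounds} and the
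weak lower semicontinuity of the $L^2$ norm.
\end{proof}

\section{Compactness and applications}
\label{sec:Proofs}

We prove Theorems \ref{thm:Main} and \ref{thm:Compact} and Corollary
\ref{cor:Invariants} in \S\ref{subsec:MainProofs}. The two statements about
K\"ahler surfaces are proved in \S\ref{subsec:Kahler}.

\subsection{Proofs of the main theorems}
\label{subsec:MainProofs}

\begin{proof}[Proof of Theorem \ref{thm:Main}]
Suppose that $\phi_\nu$ is not bounded in $C^0$. By \eqref{eq:GlobalBounds} we
may pass to a subsequence with $\|\phi_\nu\|\to\infty$, and the results of
\S\ref{sec:UC} and \S\ref{sec:Bianchi} apply. The energy identity
\eqref{eq:Energy} and the lower bound \eqref{eq:LowerBound} give
\[
\frac{4\pi^2}{n+1}D(E)\le\left(\frac{n}{n+1}-\frac12\right)\|\eta\|^2
=\frac{n-1}{2(n+1)}\|\eta\|^2.
\]
This contradicts \eqref{eq:Threshold}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:Compact}]
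When $n=1$, condition \eqref{eq:Threshold} reads $c_1(L)^2>0$. By Theorem
\ref{thm:Main} the forms $\phi_\nu$ are bounded in $C^0$. By the first
equation in \eqref{eq:Abelian}, so are the forms $F_{A_\nu}^+$.

The remainder of the argument is the usual one for the Seiberg-Witten
equations \cite[Chapter 5]{Morgan}. Fix a smooth connection $A_0$. After
gauge transformations, $a_\nu=A_\nu-A_0$ is coclosed and has bounded harmonic
part. The elliptic estimate for $d^*\oplus d^+$ bounds $a_\nu$ in $L^p_1$ for
every finite $p$. The elliptic estimate for $d_{A_0}^*\oplus d_{A_0}^-$ then
bounds $\phi_\nu$ in $L^p_1$. For $p>4$ the spaces $L^p_j$, $j\ge1$, are
algebras, so iteration bounds $(a_\nu,\phi_\nu)$ in $L^p_j$ for every $j$. A
subsequence therefore converges in $C^\infty$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:Invariants}]
The operator $d_A^*\oplus d_A^-$ is complex linear, of index $k$. Over the
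irreducible configurations, $\sM_L(g,\eta)$ is thus the zero set of a Fredholm
section, oriented by a homology orientation of $X$. By Theorem
\ref{thm:Compact} this zero set is compact, and so is its union over any path
of parameters. It therefore has a virtual fundamental class, which is
constant along paths that meet no solutions with $\phi=0$ \cite{Brussee}.

Since $\ell^2>0$, we have $\ell^+\ne0$, and $\sM_L(g,0)$ is empty by Lemma
\ref{lem:Energy}. The perturbations with harmonic part $2\pi\ell^+$ form an
affine subspace of codimension $b^+(X)$ which does not contain zero. This
proves (1) and the case $s<1$ of (2).

In the remaining case, the segment from $0$ to $\eta$ crosses this subspace
once, transversely. Since $b_1(X)=0$, the compact parametrized moduli space
has a single point with $\phi=0$. As in the wall-crossing formula for the
Seiberg-Witten invariant \cite[\S 6.9]{Morgan}, the link of this point in its
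Kuranishi model is the zero set of a section of $\mathcal{O}(1)^{\oplus q}$
over $\CC\mathbb{P}^{k+q-1}$. Here $q$ is the complex dimension of the
cokernel of $d_A^*\oplus d_A^-$. The class $U$ restricts to a generator of
$H^2(\CC\mathbb{P}^{k+q-1};\ZZ)$, so $U^{k-1}$ has value $\pm1$ on the link.
The parametrized moduli space is a cobordism from the link to
$\sM_L(g,\eta)$, and the assertion follows.
\end{proof}

\subsection{K\"ahler surfaces}
\label{subsec:Kahler}
On a K\"ahler surface with K\"ahler form $\omega$, let $\Lambda$ denote
contraction with $\omega$. For the complex orientation, the complexified
self-dual two-forms are spanned by $\omega$ and the forms of types $(2,0)$
and $(0,2)$. If $\alpha$ is a $(1,0)$-form with values in a line bundle with a
unitary connection $A$, the K\"ahler identities give
\begin{equation}
\label{eq:KahlerIdentity}
d_A^*\alpha=\partial_A^*\alpha=i\Lambda\bar\partial_A\alpha.
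\end{equation}

\begin{proof}[Proof of Proposition \ref{prop:Sharp}]
We use the reduction to a scalar equation found in \cite{BW}. Let $\Sigma$ be
a curve of genus two, and let $\theta$ be a non-zero holomorphic one-form on
$\Sigma$, with a zero at $z$. Let $X$ be the blow-up of $\Sigma\times\Sigma$
at $j$ distinct points of $\{z\}\times\Sigma$, with any K\"ahler metric. Let
$Q$ be the exceptional divisor, let $s_Q$ be its defining section, and put
$L=\mathcal{O}(-Q)$. Then $c_1(L)^2=-j$.

The pullback of $\theta$ vanishes along $Q$ as a section of $\Omega_X^1$.
Hence $\alpha=\theta/s_Q$ and $\beta=\theta s_Q$ are holomorphic one-forms
with values in $L$ and $L^{-1}$, respectively, and $\alpha\wedge\beta=0$.

Fix a Hermitian metric $h$ on $L$, with Chern connection $A_0$. Given a real
function $f$ and a constant $t>0$, let $A$ be the Chern connection of
$e^{2f}h$. Use this metric to regard $\bar\beta$ as a $(0,1)$-form with values
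in $L$, and set $\phi=t(\alpha+\bar\beta)$. Then $d_A\phi$ has type
$(2,0)+(0,2)$, so it is self-dual, and $d_A^*\phi=0$ by
\eqref{eq:KahlerIdentity}. Since $\alpha\wedge\beta=0$, the form $G$ has type
$(1,1)$. The remaining equation $G^+=0$ is therefore
\begin{equation}
\label{eq:Scalar}
\Delta f+ae^{2f}-be^{-2f}=\kappa,
\end{equation}
where $a=2t^2|\alpha|_h^2$, $b=2t^2|\beta|_h^2$, and
$\kappa=-i\Lambda F_{A_0}$.

The functions $a$ and $b$ are non-negative and not identically zero. Choose
$R>0$ so that the mean values $\epsilon_+$ of $Ra-\kappa$ and $\epsilon_-$ of
$Rb+\kappa$ are positive. Solve
\[
\Delta f_+=\kappa-Ra+\epsilon_+
\quad\text{and}\quad
\Delta f_-=\kappa+Rb-\epsilon_-.
\]
For a large constant $C$, the function $f_++C$ is a supersolution of
\eqref{eq:Scalar}, and $f_--C$ is a subsolution lying below it. Hence
\eqref{eq:Scalar} has a smooth solution.

We obtain a point of $\sM_L(g,0)$ for every $t>0$, and it satisfies
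$|\phi|^2\ge2t^2|\alpha|_h|\beta|_h$. Thus $\|\phi\|$ is unbounded on
$\sM_L(g,0)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:Kahler}]
Let $X$ be $Y$ with a K\"ahler metric $g$ and the reversed orientation. Each
$\text{spin}^c$ structure on $X$ has positive spinor bundle
$\Lambda^{1,0}_Y\otimes L$ for some line bundle $L$. Its first Chern class is
$K+2\ell$, where $\ell=c_1(L)$. Its Dirac operators are
$\sqrt2(\partial_A+\partial_A^*)$, where $A$ is a unitary connection on $L$.

For $\phi\in\Omega^{1,0}(Y;L)$, the part of $d_A\phi$ which is anti-self-dual
on $X$ is
\[
\partial_A\phi+\tfrac12(\Lambda\bar\partial_A\phi)\,\omega.
\]
By \eqref{eq:KahlerIdentity}, the Dirac equation for $\phi$ is equivalent to
the last two equations in \eqref{eq:Abelian}.

The form $\mu^+(\phi)$ is the primitive part of $2i\phi\wedge\bar\phi$. It
defines a non-zero $\U(2)$-equivariant quadratic map from positive spinors to
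self-dual forms on $X$, so it is a real multiple of the quadratic map in the
Seiberg-Witten equations. By \eqref{eq:Weitzenbock}, the equation
$F^+=-\mu^+$ makes the curvature term in the Weitzenb\"ock formula
non-negative, which is the sign convention of the Seiberg-Witten equations.
Hence, after $\phi$ is rescaled by a constant, the restriction of
\eqref{eq:Abelian} with $\eta=0$ to $(1,0)$-forms is a perturbed
Seiberg-Witten system. The perturbation comes from the curvature of the
canonical bundle.

Now suppose that $c=K+2\ell$ is a basic class. Since $b^+(X)\ge2$, this system
has a solution. By Lemma \ref{lem:Energy}, $\ell$ has non-positive square on
$X$. In the intersection form of $Y$, this says that $(K-c)^2\ge0$.

In the same intersection form we have $K^2=2\chi(Y)+3\sigma(Y)$. The
Seiberg-Witten moduli space of a basic class has non-negative expected
dimension, so $-c^2\ge2\chi(Y)-3\sigma(Y)$. Therefore
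\begin{equation}
\label{eq:Final}
0\le(K-c)^2\le6\sigma(Y)-2\,c\cdot K.
\end{equation}
As $-c$ is also a basic class, \eqref{eq:Kahler} follows.

If $c\cdot K=3\sigma(Y)$, then $\ell^2=0$ by \eqref{eq:Final}. Lemma
\ref{lem:Energy} shows that the solution found above has $G=0$ and
$d_A\phi=0$. The connection
\[
\begin{pmatrix}d_A&\phi\\ \phi^*&d\end{pmatrix}
\]
on $L\oplus\CC$ preserves the Hermitian form of signature $(1,1)$, and its
curvature is then the scalar two-form $\phi^*\wedge\phi$. It induces a flat
$\PU(1,1)$ connection, whose real Euler class is
$\pm\ell=\mp\frac12(K-c)$. This completes the proof.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Brussee}
R.~Brussee, \emph{The canonical class and the $C^\infty$ properties of
K\"ahler surfaces}, New York J. Math. \textbf{2} (1996), 103--146.

\bibitem{BW}
J.~A. Bryan and R.~Wentworth, \emph{The multi-monopole equations for K\"ahler
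surfaces}, Turkish J. Math. \textbf{20} (1996), 119--128.

\bibitem{Doan}
A.~Doan, \emph{Seiberg-Witten monopoles with multiple spinors on a surface
times a circle}, J. Topol. \textbf{12} (2019), 1--55, arXiv:1701.07942.

\bibitem{DW}
A.~Doan and T.~Walpuski, \emph{On the existence of harmonic $\ZZ_2$ spinors},
J. Differential Geom. \textbf{117} (2021), 395--449.

\bibitem{FLLevelOne}
P.~M.~N. Feehan and T.~G. Leness, \emph{$\SO(3)$ monopoles, level-one
Seiberg-Witten moduli spaces, and Witten's conjecture in low degrees},
Topology Appl. \textbf{124} (2002), 221--326, arXiv:math/0106238.

\bibitem{FLWitten}
\bysame, \emph{Superconformal simple type and Witten's conjecture}, Adv.
Math. \textbf{356} (2019), 106821.

\bibitem{FLMorse}
\bysame, \emph{Virtual Morse-Bott index, moduli spaces of pairs, and
applications to topology of smooth four-manifolds}, arXiv:2010.15789.

\bibitem{FLHermitian}
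\bysame, \emph{Almost Hermitian structures on moduli spaces of non-Abelian
monopoles and applications to the topology of symplectic four-manifolds},
arXiv:2410.13809.

\bibitem{FHP}
S.~Fushida-Hardy, R.~Harris, and B.~D. Park, \emph{Slope inequalities for the
geography problem of spin symplectic 4-manifolds}, arXiv:2608.25889.

\bibitem{GT}
D.~Gilbarg and N.~S. Trudinger, \emph{Elliptic partial differential equations
of second order}, second ed., Springer, Berlin, 1983.

\bibitem{GNY}
L.~G\"ottsche, H.~Nakajima, and K.~Yoshioka, \emph{Donaldson $=$
Seiberg-Witten from Mochizuki's formula and instanton counting}, Publ. Res.
Inst. Math. Sci. \textbf{47} (2011), 307--359.

\bibitem{Haydys}
A.~Haydys, \emph{Seiberg-Witten monopoles and flat
$\operatorname{PSL}(2,\RR)$-connections}, Adv. Math. \textbf{409} (2022).

\bibitem{HW}
A.~Haydys and T.~Walpuski, \emph{A compactness theorem for the Seiberg-Witten
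equation with multiple spinors in dimension three}, Geom. Funct. Anal.
\textbf{25} (2015), 1799--1821.

\bibitem{KW}
A.~Kapustin and E.~Witten, \emph{Electric-magnetic duality and the geometric
Langlands program}, Commun. Number Theory Phys. \textbf{1} (2007), 1--236.

\bibitem{Kotschick}
D.~Kotschick, \emph{Orientations and geometrisations of compact complex
surfaces}, Bull. London Math. Soc. \textbf{29} (1997), 145--149.

\bibitem{Kukavica}
I.~Kukavica, \emph{Quantitative, uniqueness, and vortex degree estimates for
solutions of the Ginzburg-Landau equation}, Electron. J. Differential
Equations (2000), No.~61.

\bibitem{Leung}
N.~C. Leung, \emph{Seiberg-Witten invariants and uniformizations}, Math. Ann.
\textbf{306} (1996), 31--46.

\bibitem{Miyaoka}
Y.~Miyaoka, \emph{On the Chern numbers of surfaces of general type}, Invent.
Math. \textbf{42} (1977), 225--237.

\bibitem{Morgan}
J.~W. Morgan, \emph{The Seiberg-Witten equations and applications to the
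topology of smooth four-manifolds}, Princeton Univ. Press, Princeton, NJ,
1996.

\bibitem{Parker}
G.~J. Parker, \emph{Concentrating Dirac operators and generalized
Seiberg-Witten equations}, arXiv:2307.00694.

\bibitem{Simpson}
C.~T. Simpson, \emph{Constructing variations of Hodge structure using
Yang-Mills theory and applications to uniformization}, J. Amer. Math. Soc.
\textbf{1} (1988), 867--918.

\bibitem{TaubesSymp}
C.~H. Taubes, \emph{The Seiberg-Witten invariants and symplectic forms}, Math.
Res. Lett. \textbf{1} (1994), 809--822.

\bibitem{TaubesSL2}
\bysame, \emph{Compactness theorems for $\operatorname{SL}(2;\CC)$
generalizations of the 4-dimensional anti-self dual equations},
arXiv:1307.6447.

\bibitem{TaubesU1}
\bysame, \emph{On the behavior of sequences of solutions to $\U(1)$
Seiberg-Witten systems in dimension 4}, arXiv:1610.07163.

\bibitem{WZ}
T.~Walpuski and B.~Zhang, \emph{On the compactness problem for a family of
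generalized Seiberg-Witten equations in dimension three}, Duke Math. J.
\textbf{170} (2021), 3891--3934, arXiv:1904.03749.

\end{thebibliography}
\end{document}
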